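\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem*{Remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\def\P{{\mathbb{P}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\sh}[1]{\langle #1\rangle}

\title{Superlinearity of the chemical distance in $3d$ critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that critical bond percolation on $\Z^3$ is sub-ballistic. For every $\Lambda$, the probability that an open path with at most $\Lambda n$ edges joins the origin to distance $n$ is exponentially small in $n$, at $p_c$ and slightly above it. It follows that the radial chemical distance at $p_c$ is superlinear, that the time constant of the supercritical cluster diverges as $p\downarrow p_c$, and that geodesics in critical first-passage percolation on $\Z^3$ have superlinear length. No box-crossing estimate is used. The main step is to show that an open arm confined to a thin cone has finite expected length. Otherwise, such arms in three directions could be assembled into a hierarchy of combs, and then into an infinite cluster below $p_c$.
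\end{abstract}

\maketitle

\section{Introduction}

\subsection{Chemical distance}
In Bernoulli bond percolation on $\Z^d$, let $\mathrm{dist}_c$ denote the graph distance along open edges, known as the \emph{chemical distance}. We study its radial version
\[
S_n=\mathrm{dist}_c(0,\partial B_n),\qquad B_n=[-n,n]^d,
\]
which is infinite when the origin is not connected to $\partial B_n$. Above the critical point $p_c$, chemical and Euclidean distances are comparable \cite{AP96}. At $p_c$, shortest paths are believed to be fractal in every dimension, so that
\begin{equation}\label{eqn: s-def}
\E_{p_c}[S_n\mid 0\leftrightarrow\partial B_n]\approx n^{s}\qquad\text{with } s>1.
\end{equation}
Simulations give $s\approx 1.131$ for $d=2$ and $s\approx1.376$ for $d=3$ \cite{ZYDZ12}.

Much is known in the plane. Kesten and Zhang \cite{KZ93} considered the length of the lowest crossing of a box, and Aizenman and Burchard \cite{AB99} proved that all open crossings have length at least $n^{1+c}$ with high probability. Upper bounds improving on the lowest crossing by a power of $n$ were obtained by Damron, Hanson and Sosoe \cite{DHS21} for crossings, and by Sosoe and Reeves \cite{SR20} for $S_n$. On the triangular lattice, {\DJ}ankovi\'c, Markering, Miller and Yuan \cite{DMMY26} have recently constructed the scaling limit of the chemical distance. In high dimensions, the lace expansion leads to $s=2$; see \cite{KN09,CHS23}.

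The planar lower bound depends on the Russo-Seymour-Welsh (RSW) theorem, which makes it unlikely that a long thin rectangle is crossed. No such estimate is available for tubes in $\Z^3$, and the lace expansion does not apply there. A proof that there is no infinite cluster at $p_c$ has been announced \cite{OAI26}, but that statement does not constrain the shape of long open paths, and we do not use it. To our knowledge, it has remained open whether the critical chemical distance in three dimensions grows faster than linearly. We show that it does.

\begin{Theorem}\label{thm:main}
Consider bond percolation on $\Z^3$. For every $\Lambda<\infty$ there exist $p_\Lambda>p_c$ and $c,C>0$ such that
\begin{equation}\label{eqn:mainresult}
\P_p(S_n\le\Lambda n)\le Ce^{-cn}\qquad\text{for all } n\ge1 \text{ and } p\le p_\Lambda .
\end{equation}
In particular,
\begin{equation}\label{eqn: radial}
\lim_{n\to\infty}\frac1n\,\E_{p_c}[S_n\mid 0\leftrightarrow\partial B_n]=\infty .
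\end{equation}
\end{Theorem}

Since \eqref{eqn:mainresult} survives a union bound over starting points, it applies equally to the shortest crossing of a cube and to all pairs of macroscopically separated points in it.

For $p>p_c$, let $[x]$ be the vertex of the infinite cluster closest to $x$. There is a norm $\mu_p$, the \emph{time constant}, such that $\mathrm{dist}_c([0],[nx])/n\to\mu_p(x)$ almost surely \cite{AP96,GM04}. Gu, Hutchcroft and Li \cite{GHL26} recently showed that $\mu_p(e_1)\asymp(p-p_c)^{-1/2}$ for $d\ge11$. Theorem \ref{thm:main} gives divergence for $d=3$.

\begin{Cor}\label{cor: mu}
On $\Z^3$, we have $\inf_{|x|=1}\mu_p(x)\to\infty$ as $p\downarrow p_c$.
\end{Cor}

Kesten \cite[p.~259]{Kesten86} asked about superlinearity of geodesics in first-passage percolation when the edges of weight zero have density $p_c$. Damron and Tang \cite{DT19} proved it on $\Z^2$, with a power of the distance. We obtain superlinearity on $\Z^3$.

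\begin{Cor}\label{cor: fpp}
Give the edges of $\Z^3$ i.i.d.\ nonnegative weights $t_e$ with $\P(t_e=0)=p_c$ and $\E t_e<\infty$. Let $N_n$ be the least number of edges of a geodesic from $0$ to $\partial B_n$. Then $N_n/n\to\infty$ almost surely. The same holds for geodesics from $0$ to $ne_1$, with $N_n=\infty$ if there is none.
\end{Cor}

We do not prove that $s>1$ in \eqref{eqn: s-def}. The rate of divergence given by our argument is explicit but very slow; see the remark in Section \ref{sec: conclusion}. The proof also does not cover $4\le d\le10$, for a reason explained next.

\subsection{Overview of the paper}
As in \cite{AB99}, we begin by observing that a path of linear length must be nearly straight on most scales. In Section \ref{sec: arms} we find on such a path many vertices with two disjoint straight arms, each of $M$ coarse-grained steps. Let $a(M)$ be the probability of one such arm. At scale $M$ there are of order $M^3$ positions for the vertex, while the path supplies of order $M$ vertices. A counting argument in the spirit of Hammersley \cite{Hammersley57} therefore excludes the path once $M^2a(M)^2$ is small. In dimension $d$ the relevant quantity would be $M^{d-1}a(M)^2$, and this is where we need $d=3$.

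We thus need $a(M)=o(1/M)$, and we prove that $\sum_Ma(M)<\infty$. This follows from Proposition \ref{prop:main}, which bounds the expected length of an arm in a thin cone. It is stated in Section \ref{sec: proof} and proved in Section \ref{sec: combs}.

Here is the idea of Section \ref{sec: combs}. By symmetry, straight arms come in three linearly independent directions. From the points of an arm in the first direction we try to grow arms in the second. If the cones have aperture $\epsilon$, two attempts started at distance $s$ are independent up to length of order $s/\epsilon$. If the expected length is large, the result is a comb whose teeth have total length $G$ times that of its spine, for a large constant $G$. The teeth offer $G$ times as many starting points for arms in the third direction. When $\epsilon$ is small, the interference between these new attempts at most doubles. We then repeat the construction at larger scales, with combs in place of arms. The portions of the expected length needed for successive steps form a geometric series. If the expected length exceeded its sum, an arm would eventually produce arms of its own size with high probability, and a block argument would give percolation for some $p<p_c$.

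Using cone points and lattice symmetries to contradict ballisticity is an idea of Duminil-Copin and Hammond \cite{DCH13}, who treated self-avoiding walk. Their surgery does not transfer directly, because a percolation configuration can contain many paths. Contradicting criticality by a block construction goes back to \cite{BGN91,BG90}, and our second moment bound is of the capacity type familiar from \cite{Lyons92}. The new ingredient is the iteration of combs.

\subsection{Notations}\label{sec: notations}
From now on $d=3$. We write $|x|$ for the Euclidean norm, $|J|$ for the Lebesgue measure of $J\subset\R$, and $\#$ for the cardinality of a set or the number of edges of a path. Logarithms are in base $2$. The \emph{level} of $x\in\R^3$ is
\[
\tau(x)=x_1+x_2+x_3 .
\]
Each edge joins two consecutive levels. We let $\cF_t$ be the $\sigma$-algebra generated by the edges with both endpoints at level at most $t$. We order $\Z^3$ by level, breaking ties lexicographically, and denote this order by $\prec$.

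We use the van den Berg-Kesten (BK) inequality \cite{BK85}: the probability that increasing local events occur on disjoint sets of open edges is at most the product of their probabilities.

We also use the discrete maximal inequality. For $e_0,\dots,e_{K-1}\ge0$ and $\lambda>0$,
\begin{equation}\label{eqn: maximal}
\#\Big\{1\le k\le K:\ \sum_{k-l\le b<k}e_b>\lambda l\ \text{ for some }1\le l\le k\Big\}\le\frac1\lambda\sum_{b<K}e_b .
\end{equation}
To see this, take the largest such $k$, charge the $l$ indices in $(k-l,k]$ to the corresponding sum, and repeat with $k-l$ in place of $K$. The same bound holds for forward sums.

\subsection{Adapted sets and a product inequality}
A random set $A\subset\Z^3$ is \emph{adapted} if it is almost surely finite and $\{x\in A\}\in\cF_{\tau(x)}$ for every $x$. We will grow paths from adapted sets in several disjoint regions at once. The starting points in one region may depend on the edges in the others, so the outcomes are not independent. The following lemma replaces independence.

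\begin{Lemma}\label{lem: product}
Let $V_1,\dots,V_m$ be sets of vertices and $D_1,\dots,D_m$ pairwise disjoint sets of edges. For each finite $A\subset V_k$, let $f_k(A)\ge0$ be a function of finitely many edges of $D_k$. Suppose that $\E f_k(A)\le1$ for all $k$ and all adapted $A\subset V_k$. Then
\[
\E\prod_{k=1}^mf_k(A_k)\le1\qquad\text{for all adapted } A_k\subset V_k .
\]
\end{Lemma}

\begin{proof}
By Fatou's lemma we may assume that all $V_k$ and $D_k$ are finite, and lie in the levels $(t_0,t_1]$. By backward induction we define functions $U_k^t$ of the set $A\cap\{\tau\le t\}$ and of the edges of $D_k$ up to level $t$. Put $U_k^{t_1}=f_k$. Let $\tilde U_k^t$ be the maximum of $U_k^t$ over the choice of $A\cap\{\tau=t\}$. Let $U_k^{t-1}$ be the average of $\tilde U_k^t$ over the edges between levels $t-1$ and $t$.

Making a maximizing choice at each level defines an adapted set $A$ with $\E f_k(A)=U_k^{t_0}$. Hence $U_k^{t_0}\le1$. Now evaluate the functions at the given sets $A_k$. Conditionally on $\cF_{t-1}$, the variables $\tilde U_k^t$ depend on disjoint sets of edges. Therefore
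\[
\E\Big[\prod_kU_k^t\ \Big|\ \cF_{t-1}\Big]\le\E\Big[\prod_k\tilde U_k^t\ \Big|\ \cF_{t-1}\Big]=\prod_kU_k^{t-1},
\]
and the lemma follows by iteration.
\end{proof}

\section{Straight arms along a short path}\label{sec: arms}

In this section $p=p_c$. Let $\eta\in(0,1/12]$ be a constant, to be fixed in Section \ref{sec: proof}, and put $\beta=(\eta/30)^2$. Fix a finite set $\mathcal U=-\mathcal U$ of unit vectors such that every unit vector is within $\sqrt\beta$ of $\mathcal U$.

\subsection{Definition of skeletons and straight arms}
Let $\gamma$ be a self-avoiding path from the origin, and let $\rho\ge2$. Put $x_0=0$, and let $x_{b+1}$ be the first vertex of $\gamma$ after $x_b$ at distance at least $\rho$ from $x_b$, as long as there is one. The resulting sequence $x_0,\dots,x_m$ is the \emph{$\rho$-skeleton} of $\gamma$. Its steps have length in $[\rho,\rho+1]$. We set $\cL_\rho(\gamma)=\rho m$. If $\gamma$ ends on $\partial B_n$, then $n\le2\rho(m+1)$, so
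\begin{equation}\label{eqn: length}
n/2-\rho\le\cL_\rho(\gamma)\le\#\gamma .
\end{equation}

\begin{Definition}
Let $u$ be a unit vector. A \emph{$(u,\rho,M)$-arm} from $x$ is a self-avoiding path divided into $M$ consecutive portions by vertices $x=x_0,x_1,\dots,x_M$, such that each portion has diameter at most $3\rho$ and
\begin{equation}\label{eqn: arm}
\sum_{b<k}|x_{b+1}-x_b-\rho u|\le\eta\rho k\qquad\text{for }1\le k\le M .
\end{equation}
Let $A_\rho(x,M)$ be the event that there is an open $(u,\rho,M)$-arm from $x$ for some $u\in\mathcal U$, and let $a_\rho(M)=\P(A_\rho(0,M))$.
\end{Definition}

Note that $a_\rho(M)$ is nonincreasing in $M$. The next lemma, proved in the rest of this section, shows that open paths lose a fixed fraction of their length under coarse-graining if straight arms are rare enough.

\begin{Lemma}\label{lem: shorten}
Let $\rho\ge4/\beta$, and suppose that
\begin{equation}\label{eqn: rare}
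2^{28}\rho^3M^2a_\rho(M)^2\le1 .
\end{equation}
Put $\rho'=320M\rho/\beta$. With probability at least $1-4\cdot2^{-n/\rho'}$, every open self-avoiding path $\gamma$ from $0$ to $\partial B_n$ satisfies
\begin{equation}\label{eqn: shorten}
\cL_{\rho'}(\gamma)\le(1-\beta/8)\,\cL_\rho(\gamma).
\end{equation}
\end{Lemma}

Put $H=10M$. Group the steps of the $\rho$-skeleton into $K=\lfloor m/H\rfloor$ consecutive \emph{blocks} of $H$ steps, followed by a remainder. A block is \emph{straight} if its endpoints are at distance at least $(1-\beta)H\rho$.

\subsection{Paths with few straight blocks}\label{sec: few}
Suppose that fewer than $K/2$ blocks are straight. The polygon through the endpoints of the blocks then has length at most
\[
KH(\rho+1)-\tfrac12K\beta H\rho\le(1-\beta/4)\cL_\rho(\gamma).
\]
Move each point of the $\rho'$-skeleton to the initial point of the block, or of the remainder, in which it lies. This moves it by at most $2H\rho$. The new points appear in order along the polygon, and consecutive ones are at distance at least $\rho'-4H\rho=(1-\beta/8)\rho'$. Hence $(1-\beta/8)\cL_{\rho'}(\gamma)\le(1-\beta/4)\cL_\rho(\gamma)$, which implies \eqref{eqn: shorten}.

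\subsection{Paths with many straight blocks}
Consider a straight block with steps $s_0,\dots,s_{H-1}$, and let $u_0$ be the unit vector in the direction of their sum. Then
\[
\sum_b|s_b-\rho u_0|^2\le H\big((\rho+1)^2-2(1-\beta)\rho^2+\rho^2\big)\le3\beta H\rho^2 .
\]
By the Cauchy-Schwarz inequality, some $u\in\mathcal U$ satisfies
\[
\sum_b|s_b-\rho u|\le3\sqrt\beta\,H\rho=\eta\rho M .
\]
Apply \eqref{eqn: maximal} with $\lambda=\eta\rho$, forward and backward. Among the skeleton points at least $M$ steps from both ends of the block, at most $2M$ are exceptional. From each of the others, $\gamma$ provides a $(u,\rho,M)$-arm going forward and a $(-u,\rho,M)$-arm going backward, both inside the block. We call these points \emph{regular}. Each straight block has at least $H/2$ of them.

Let $E_K$ be the event that some open self-avoiding path from $0$ has exactly $K$ blocks, at least $L=\lceil K/2\rceil$ of which are straight. We claim that
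\begin{equation}\label{eqn: EK}
\P(E_K)\le2^{-K}.
\end{equation}
Let $\mathcal N$ count the choices of integers $0=b_0<b_1<\dots<b_L\le K$ and vertices $0=z_0,z_1,\dots,z_L$ such that
\begin{itemize}
\item $|z_l-z_{l-1}|\le4\rho H(b_l-b_{l-1})$ for $1\le l\le L$;
\item two copies of each event $A_\rho(z_l,M)$, $1\le l\le L$, all occur disjointly.
\end{itemize}
On $E_K$ we may pick any regular point from each of $L$ straight blocks, so $\mathcal N\ge(H/2)^L$.

On the other hand, there are at most $2^K$ choices of $(b_l)$. For each of them, the number of choices of $(z_l)$ is at most
\[
\prod_{l}\big(9\rho H(b_l-b_{l-1})\big)^3\le8^K(9\rho H)^{3L}.
\]
The BK and Markov inequalities, together with \eqref{eqn: rare}, give
\[
\P(E_K)\le16^K\Big(\frac{2(9\rho H)^3a_\rho(M)^2}{H}\Big)^L\le16^K2^{-10L}\le2^{-K}.
\]
This proves \eqref{eqn: EK}.

A path from $0$ to $\partial B_n$ has $K\ge n/(2\rho H)-1\ge n/\rho'-1$ blocks. Summing \eqref{eqn: EK} over these $K$ and using Section \ref{sec: few} proves Lemma \ref{lem: shorten}.\qed

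\section{Proof of Theorem \ref{thm:main}}\label{sec: proof}

We now state our main estimate, and use it to verify \eqref{eqn: rare}.

\subsection{Cones and lifetimes}
Fix $R\ge10$ and a vector $v$ with
\begin{equation}\label{eqn: v}
\tau(v)=1,\qquad \tfrac12\le|v|^2\le3 .
\end{equation}
Every direction is of this form up to a symmetry of $\Z^3$. Indeed, after permuting coordinates and changing signs, a unit vector $u$ satisfies $u_1\ge u_2\ge-u_3\ge0$. Then $1/\sqrt3\le\tau(u)\le\sqrt2$, and $v=u/\tau(u)$ satisfies \eqref{eqn: v}.

Let $v^1=v$, $v^2$, $v^3$ be obtained by permuting the coordinates of $v$ cyclically. They form a circulant matrix with eigenvalues $1,\lambda,\bar\lambda$, where $1+2|\lambda|^2=3|v|^2$. Its singular values therefore lie in $[1/2,2]$. Let $X_1(x),X_2(x),X_3(x)$ be the coordinates of $x$ in the basis $Rv^1,Rv^2,Rv^3$. Then
\begin{equation}\label{eqn: coords}
|X_i(x)|\le2|x|/R,\qquad h(x):=X_1(x)+X_2(x)+X_3(x)=\tau(x)/R .
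\end{equation}
We call $h(x-y)$ the \emph{height} of $x$ above $y$. The distance transverse to direction $i$ is
\[
d_i(x,y)=\max_{j\ne i}|X_j(x-y)| .
\]
For $0<\epsilon\le1/8$, the \emph{cone} at $y$ in direction $i$ is
\[
K_i(y)=\{y\}\cup\{x\in\Z^3:\ h(x-y)>0,\ d_i(x,y)\le1+\epsilon h(x-y)\}.
\]
For $x\in K_i(y)$ we have
\begin{equation}\label{eqn: height}
\tfrac34h(x-y)-2\le X_i(x-y)\le\tfrac54h(x-y)+2 .
\end{equation}

\begin{Definition}
A vertex $z\neq y$ is an \emph{$i$-tip} of $y$ if it is joined to $y$ by an open path in $K_i(y)\cap\{\tau\le\tau(z)\}$. The \emph{lifetime} $\ell_i(y)$ is the supremum of the integers $n\ge0$ with the following property. For each integer $1\le m\le n$, at least $0.99m$ of the intervals $[0,1),\dots,[m-1,m)$ contain $X_i(z-y)$ for some $i$-tip $z$ of $y$.
\end{Definition}

By symmetry all the $\ell_i(y)$ have the same law. We write $\ell$ for a variable with this law, and $\pi(n)=\P(\ell\ge n)$. By \eqref{eqn: height},
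\begin{equation}\label{eqn: local}
\{\ell_i(y)\ge n\}\ \text{ depends only on the edges of $K_i(y)$ up to height $4n$ above $y$.}
\end{equation}

\begin{Prop}\label{prop:main}
There are absolute constants $\epsilon>0$ and $C_0<\infty$ such that $\E_p\ell\le C_0$ for all $p\le p_c$, all $R\ge10$ and all $v$ satisfying \eqref{eqn: v}.
\end{Prop}

The proof is given in Section \ref{sec: combs}. We fix this $\epsilon$, and take $\eta=\min\{\epsilon/6,10^{-7}\}$ in Section \ref{sec: arms}.

\subsection{From straight arms to lifetimes}

\begin{Lemma}\label{lem: arm-life}
Let $v$ satisfy \eqref{eqn: v}, and let $u=v/|v|$, $R=1000\rho$ and $n\ge1$. If there is an open $(u,\rho,4000n)$-arm from $x_0$, then $\ell_1(y)\ge n$ for some $y$ with $|y-x_0|\le23\rho$.
\end{Lemma}

\begin{proof}
Let $x$ be a vertex of the arm between $x_k$ and $x_{k+1}$. We have $\tau(u)\ge1/2$, $\eta\le1/12$ and $|\tau(\cdot)|\le2|\cdot|$. Hence \eqref{eqn: arm} gives
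\begin{equation}\label{eqn: drift}
|x-x_0-k\rho u|\le\eta\rho k+3\rho,\qquad\tau(x-x_0)\ge k\rho/3-6\rho .
\end{equation}
Let $y$ be the last vertex of minimal level on the arm. By \eqref{eqn: drift}, it lies in one of the first $19$ portions, and $|y-x_0|\le23\rho$. If $x$ comes after $y$, then $\tau(x-y)>0$ and $k\rho\le3\tau(x-y)+18\rho$. Since $X_2(u)=X_3(u)=0$, it follows that
\[
d_1(x,y)\le2(\eta\rho k+26\rho)/R\le1+6\eta\,h(x-y).
\]
So the arm stays in $K_1(y)$ after $y$.

Call $k\geq1$ \emph{clean} if $\sum_{k-l\le b<k}|x_{b+1}-x_b-\rho u|\le\rho l/12$ for all $1\le l\le k$. For clean $k$, let $z$ be a vertex of maximal level on the arm between $x_0$ and $x_k$. The argument locating $y$, run backward from $x_k$, shows that $z$ lies in one of the $19$ portions preceding $x_k$, and that $|z-x_k|\le23\rho$. If also $k\ge39$, then $z$ comes after $y$. In that case $z$ is a $1$-tip of $y$, and $|X_1(z-x_k)|\le0.046$.

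Fix $1\le m\le n$ and put $K=4000m$. The sequence $X_1(x_k-y)$ starts in $[-0.046,0.046]$ and has steps of size at most $0.006$. At $k=K$ it is at least $K/3000-0.046\ge m$. So for each integer $0\le q<m$ it visits $[q+\frac13,q+\frac23]$ at some time $39\le k_q\le K$, and these times are distinct. If $k_q$ is clean, then $[q,q+1)$ contains $X_1(z-y)$ for a tip $z$. By \eqref{eqn: maximal} and \eqref{eqn: arm}, at most $12\eta K\le m/100$ of the $k_q$ are not clean.
\end{proof}

\subsection{Conclusion}\label{sec: conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem: arm-life} and Proposition \ref{prop:main} to each $u\in\mathcal U$, after a lattice symmetry, and sum over the position of $y$. We find
\begin{equation}\label{eqn: summable}
\sum_{M\ge1}a_\rho(M)\le C\rho^3\qquad\text{for all }\rho\ge2 .
\end{equation}
As $a_\rho$ is nonincreasing, $Ma_\rho(M)\to0$ when $M\to\infty$. So for each $\rho$, condition \eqref{eqn: rare} holds for some $M$.

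Put $\rho_0=4/\beta$, and let $\rho_{k+1}=\rho_k'$ be given by Lemma \ref{lem: shorten}. For $n\ge4\rho_k$, that lemma and \eqref{eqn: length} yield
\begin{equation}\label{eqn: iterate}
\P_{p_c}\big(S_n<\tfrac14(1-\beta/8)^{-k}n\big)\le4k\,2^{-n/\rho_k}.
\end{equation}
Choosing $k$ large in terms of $\Lambda$ proves \eqref{eqn:mainresult} at $p_c$, and hence for $p\le p_c$.

For $p>p_c$, obtain a critical configuration by keeping each $p$-open edge with probability $p_c/p$. This shows that
\[
\P_p(S_n\le\Lambda n)\le(p/p_c)^{\Lambda n}\,\P_{p_c}(S_n\le\Lambda n),
\]
which still decays exponentially when $p$ is close enough to $p_c$.

Finally, Hammersley's criterion \cite{Hammersley57} gives $\P_{p_c}(0\leftrightarrow\partial B_n)\ge cn^{-2}$. Therefore $\P_{p_c}(S_n\le\Lambda n\mid0\leftrightarrow\partial B_n)\to0$ for every $\Lambda$, and \eqref{eqn: radial} follows.
\end{proof}

\begin{Remark}
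Summing \eqref{eqn: summable} over dyadic scales shows that \eqref{eqn: rare} holds for some $M\le\exp(C\rho^5)$. Take $k$ maximal with $\rho_k\le n^{1/3}$ in \eqref{eqn: iterate}. The ratio in \eqref{eqn: radial} is then seen to be at least $c\exp(c\log^*n)$, where $\log^*$ is the iterated logarithm.
\end{Remark}

\begin{proof}[Proof of Corollary \ref{cor: mu}]
Let $p_c<p\le p_\Lambda$. By \eqref{eqn:mainresult} and the Borel-Cantelli lemma, almost surely every vertex $y$ satisfies $\mathrm{dist}_c(y,z)>\Lambda\|z-y\|_\infty$ for all but finitely many $z$. Taking $y=[0]$ and $z=[nx]$ gives $\mu_p(x)\ge\Lambda\|x\|_\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: fpp}]
Fix $\Lambda$, and choose $t>0$ such that $p:=\P(t_e\le t)<p_\Lambda$. Let $F_n$ be the event that some path from $0$ to $\partial B_n$ has at most $\Lambda n$ edges, of which at most $\alpha n$ have weight above $t$. Declare the edges of weight at most $t$ open, and open each other edge independently with probability $(p_\Lambda-p)/(1-p)$. This gives
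\[
(p_\Lambda-p)^{\alpha n}\,\P(F_n)\le\P_{p_\Lambda}(S_n\le\Lambda n).
\]
So $\P(F_n)$ is summable for small $\alpha>0$. Almost surely, for large $n$, every self-avoiding path from $0$ to $\partial B_n$ with at most $\Lambda n$ edges thus has weight at least $\alpha tn$. But when $\P(t_e=0)\ge p_c$ and $\E t_e<\infty$, the passage time from $0$ to $ne_1$ is almost surely $o(n)$ \cite[Theorem 6.1]{Kesten86}. Such a path is therefore not a geodesic.
\end{proof}

\section{Bounding the lifetime: growing combs from thin cones}\label{sec: combs}

This section proves Proposition \ref{prop:main}. By \eqref{eqn: local}, each $\pi(n)$ is a polynomial in $p$. It is therefore enough to find a bound that is uniform in $p<p_c$. We fix such a $p$, so that all clusters and all lifetimes are finite. We write
\[
\delta=128\epsilon,
\]
and take $\delta\le2^{-6}$ to be a power of $2$. Its value is fixed in Section \ref{sec: comb}.

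\subsection{Gauges}
For a set $A$ and $r\le\infty$, let $\cR_r(A)$ be the set of vertices $z$ joined to some $y\in A$ by an open path, possibly of length zero, whose vertices $x$ all satisfy
\[
\tau(x)\le\tau(z),\qquad\max_i|X_i(x-y)|\le r .
\]
If $A$ is adapted, then so is $\cR_r(A)$. Moreover $\cR_s(\cR_r(A))\subset\cR_{r+s}(A)$.

Let $s\ge1$ be a power of $2$. An \emph{$i$-slab of width $s$} is a set $\{qs\le X_i<(q+1)s\}$ with $q\in\Z$. A \emph{$j$-column of width $s$} is the intersection of an $i$-slab and a $k$-slab of width $s$, where $\{i,j,k\}=\{1,2,3\}$. We write $\sh A_i$ for the number of $i$-slabs of width $1$ that meet $A$.

Points make good starting points for arms in direction $j$ if not too many of them share a $j$-column. The next definition quantifies this.

\begin{Definition}
A \emph{gauge} is a pair $(r,g)$, where $r\ge8$ is a power of $2$ and $g$ is a nondecreasing function from $\{1,2,4,\dots\}$ to the positive integers, equal to a constant $N$ on arguments larger than $r$. A set is \emph{$j$-sparse} if it has at most $N$ points in all, and at most $g(s)$ points in each $j$-column of width $s$, for every $s$. We let $\capa_j(S)$ be the largest cardinality of a $j$-sparse subset of $S$.
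\end{Definition}

We extend $g$ to $[1,\infty)$ by rounding the argument up to a power of $2$. To a gauge we attach the quantities
\[
\nu=\frac Nr,\qquad W=\E\,g(\delta\ell\vee8),\qquad n_0=\frac r\delta,\qquad\Psi(n)=\nu\,\E[\ell\wedge n;\ \ell\ge n_0].
\]
Here $\nu$ is the number of starting points per unit length, and $W$ measures how many of them one arm interferes with.

Every adapted set $S$ has an adapted $j$-sparse subset $I$ with $\#I=\capa_j(S)$. To construct it, scan $S$ in the order $\prec$, and keep a point whenever this preserves sparseness. If $\#I=N$, then $I$ is clearly optimal. If $\#I<N$, every rejected point lies in a column that $I$ fills to its limit. Two $j$-columns are nested or disjoint, so the maximal filled columns are disjoint. No sparse subset of $S$ has more points than $I$ in any of these columns, or outside their union. We call $I$ the \emph{greedy subset} of $S$.

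\begin{Definition}
A gauge $(r,g)$ is \emph{$c$-admissible} if, for all $i\ne j$ and every adapted set $A$ contained in a fixed $i$-slab of width $r$,
\[
\E\capa_j(\cR_r(A))\ge c\,\nu\,\E\sh A_i .
\]
It is \emph{admissible} if it is $\frac12$-admissible.
\end{Definition}

The gauge with $r=8$ and $g\equiv1$ is admissible, since $A\subset\cR_r(A)$. The next lemma restores the constant $\frac12$, and so prevents it from deteriorating in the iteration.

\begin{Lemma}\label{lem: amplify}
If $(r,g)$ is $c$-admissible, where $c\le1$ is a power of $2$, then $(4r/c,g)$ is admissible.
\end{Lemma}

\begin{proof}
Let $A$ be adapted and contained in an $i$-slab of width $\bar r=4r/c$. Let $A_q$ be its parts in the slabs of width $r$, and put
\[
\alpha_q=c\sh{A_q}_i/r,\qquad b_q=\capa_j(\cR_r(A_q))/N,\qquad b=\capa_j(\cR_{\bar r}(A))/N .
\]
By assumption $\E[(1-b_q)(1+\alpha_q)]\le1$, and this holds for any adapted subset of slab $q$ in place of $A_q$. For a given subset, $b_q$ depends only on edges in the slabs $q-1,q,q+1$.

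Restrict $q$ to one residue class modulo $4$, and let $\alpha=\sum_q\alpha_q\le1$. Take a $j$-sparse subset of each $\cR_r(A_q)$. A $j$-column of width at most $r$ meets at most one of them. So any $N$ or fewer points of their union form a sparse set. It follows that
\[
1-b\le\Big(1-\sum_qb_q\Big)_+\le\prod_q(1-b_q).
\]
Lemma \ref{lem: product} now gives $\E[(1-b)(1+\alpha)]\le1$, whence $\E\alpha\le2\E b$. Averaging over the four classes yields $\E\sh A_i/\bar r\le2\E b$, as required.
\end{proof}

From here through Section \ref{sec: comb}, $(r,g)$ is a fixed admissible gauge.

\begin{Lemma}\label{lem: spread}
Let $i\ne j$ and let $A$ be adapted. There is an adapted set $I=I_{ij}(A)\subset\cR_r(A)$ such that
\begin{enumerate}
\item $I$ has at most $g(s)$ points in each $j$-column of width $s\le r$;
\item $I$ has at most $N$ points in each $i$-slab of width $r$;
\item $\E\#I\ge\frac\nu8\,\E\sh A_i$.
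\end{enumerate}
It is a function of $A$ and of the edges within distance $r$ of $A$ in the norm $\max_k|X_k|$.
\end{Lemma}

\begin{proof}
Let $A_q$ be the parts of $A$ in the $i$-slabs of width $r$, and let $I_q$ be the greedy $j$-sparse subset of $\cR_r(A_q)$. Take the union of the $I_q$ over the residue class modulo $4$ for which its expected cardinality is largest.
\end{proof}

Suppose that $A$ lies in an $i$-slab of width $w\ge r$. By (1) and (2), for every $y$ and every $s\ge8$,
\begin{equation}\label{eqn: phi}
\#\{z\in I:\ d_j(y,z)\le s\}\le\varphi(s):=9g(s)+4\nu(s\wedge w)\one_{\{s>r\}} .
\end{equation}
We also have
\begin{equation}\label{eqn: Phi}
\#I\le3\nu w,\qquad\E\,\varphi(\delta\ell\vee8)\le9W+4\delta\Psi(w/\delta).
\end{equation}

\subsection{Growing arms from an adapted set}
Let $K_j^+(y)$ be the cone defined with $2\epsilon$ in place of $\epsilon$. Suppose that each vertex $y$ is assigned a random interval $J(y)\subset\R$ of bounded length, possibly empty. We call the family \emph{$j$-local} if, for each $y$ and $n\ge1$, on the event $\{\ell_j(y)<n\}$ the interval $J(y)$ is determined by the edges of $K_j^+(y)$ up to height $15n$ above $y$. In particular, $J(y)$ is then a function of the edges of $K_j^+(y)$, and is independent of $\cF_{\tau(y)}$. Write $p_y(t)=\P(t\in J(y))$.

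\begin{Lemma}\label{lem: launch}
Let $A$ be adapted and contained in an $i$-slab of width $w\ge r$, and let $I=I_{ij}(A)$. Let $(J(y))$ be $j$-local. Suppose that $\E|J(y)|\ge a>0$ for all $y$, and that almost surely $\sum_{z\in I}p_z(t)\le b$ for all $t$. Then
\[
\E\Big|\bigcup_{y\in I}J(y)\Big|\ge\frac{a\,\nu\,\E\sh A_i}{32\,\big(9W+4\delta\Psi(w/\delta)+b\big)} .
\]
\end{Lemma}

\begin{proof}
Put $\Phi=9W+4\delta\Psi(w/\delta)$ and $\theta=1/(2\Phi+2b)\le1$. Using extra randomness, retain each vertex $y$ independently with probability $\theta_y=\theta a/\E|J(y)|\le\theta$. Bonferroni's inequality for the retained intervals gives
\begin{equation}\label{eqn: bonf}
\E\Big|\bigcup_{y\in I}J(y)\Big|\ge\theta a\,\E\#I-\sum_{y\prec z}\theta_y\theta_z\,\E\big[\one_{\{y,z\in I\}}|J(y)\cap J(z)|\big].
\end{equation}

Fix $y\prec z$ and let $D=d_j(y,z)$. Put $n=\lceil D/\delta\rceil$ if $D>8$, and $n=0$ otherwise. When $D>8$, the part of $K_j^+(y)$ up to height $15n$ is disjoint from $K_j^+(z)$. Indeed, since $\tau(z)\ge\tau(y)$, a common vertex would force $D\le2+60\epsilon n<D$. In both cases, $J(z)$ is therefore independent of the triple
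\[
\one_{\{y,z\in I\}},\qquad\one_{\{\ell_j(y)\ge n\}},\qquad\one_{\{\ell_j(y)<n\}}\one_{J(y)} .
\]
On $\{\ell_j(y)\ge n\}$ we bound $|J(y)\cap J(z)|$ by $|J(z)|$, and we note that $D\le\delta\ell_j(y)\vee8$ on this event. Integrating out $J(z)$, we see that the term of $(y,z)$ in \eqref{eqn: bonf} is at most
\[
\theta^2a\,\P\big(y,z\in I,\ D\le\delta\ell_j(y)\vee8\big)+\theta\,\theta_y\,\E\Big[\one_{\{y,z\in I\}}\int_{J(y)}p_z(t)\,dt\Big].
\]

Sum over $z$ inside the expectations, using the almost sure bounds \eqref{eqn: phi} and $\sum_{z\in I}p_z\le b$. Then sum over $y$, using that $\{y\in I\}$ is independent of $\ell_j(y)$ and $J(y)$. By \eqref{eqn: Phi}, the total is at most $\theta^2a(\Phi+b)\E\#I=\frac12\theta a\,\E\#I$. We conclude by Lemma \ref{lem: spread}(3).
\end{proof}

\subsection{A finite-size criterion}
If an arm of length $n$ were likely to produce many transverse arms of length $n$, there would be an infinite cluster. This gives the following bound.

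\begin{Lemma}\label{lem: criterion}
There is an absolute constant $C_1\ge1$, not depending on $\delta$, such that for every power of two $n\ge n_0$,
\[
\nu\,n\,\pi(n)\le C_1\big(W+\delta\Psi(n)\big).
\]
\end{Lemma}

\begin{proof}
We may assume that $\pi(n)>0$. Put $V=W+\delta\Psi(n)$, $T=\nu n\pi(n)/V$ and $w=\delta n\ge r$. We must bound $T$. Say that a set $A$ \emph{launches} in direction $j$ if some $y\in\cR_r(A)$ has $\ell_j(y)\ge n$.

\emph{One slab.} Let $i\ne j$, and let $A$ be adapted and contained in an $i$-slab of width $w$. Take $J(y)=[0,1]$ if $\ell_j(y)\ge n$, and $J(y)=\emptyset$ otherwise. By \eqref{eqn: Phi}, Lemma \ref{lem: launch} applies with $a=\pi(n)$ and $b=3\nu w\pi(n)\le3\delta\Psi(n)$. It gives
\[
\P(A\text{ launches})\ge\lambda\,\E\sh A_i,\qquad\lambda=\frac T{384n} .
\]
Since $T\le1/\delta$, we have $\lambda\sh A_i\le1$, and so $2^{\lambda\sh A_i}\le1+\lambda\sh A_i$. Therefore
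\begin{equation}\label{eqn: one-slab}
\E\big[2^{\lambda\sh A_i};\ A\text{ does not launch}\big]\le1 .
\end{equation}

\emph{Many slabs.} By \eqref{eqn: local}, whether a given subset of the slab launches depends on edges whose $X_i$-coordinate is within $r+1+4\epsilon n\le2w$ of the slab. We may thus apply Lemma \ref{lem: product} and \eqref{eqn: one-slab} to the slabs in one residue class modulo $8$. By Markov's inequality and a union bound over the classes, every adapted set $A$ contained in finitely many fixed $i$-slabs satisfies
\begin{equation}\label{eqn: many-slabs}
\P\big(\sh A_i\ge n/50,\ A\text{ does not launch}\big)\le\zeta:=8\cdot2^{-T/(384\cdot400)} .
\end{equation}

\emph{Boxes.} Let $\sigma=n/16$, so that $3w\le\sigma$. For $k,l\in\Z$ define
\begin{align*}
Q^1_{k,l}&=\{k\sigma\le X_1<(k+1)\sigma,\ \ l\sigma-2w\le X_2\le(l+1)\sigma+2w\},\\
Q^2_{k,l}&=\{k\sigma-2w\le X_1\le(k+1)\sigma+2w,\ \ l\sigma\le X_2<(l+1)\sigma\}.
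\end{align*}
Fix a finite set $A_0\subset Q^1_{0,0}$ with $\sh{A_0}_1\ge n/50$; one exists because $R\ge10$. Let $\mathcal S=\cR_\infty(A_0)$, which is finite and adapted. A box $Q=Q^i_{k,l}$ is \emph{full} if $\sh{\mathcal S\cap Q}_i\ge n/50$. It is \emph{bad} if it is full and $\mathcal S\cap Q$ does not launch in direction $3-i$.

Whether a given subset of $Q$ launches depends on edges within $6n$ of $Q$ in the coordinates $X_1,X_2$. Consider $m$ boxes whose indices $(k,l)$ are pairwise more than $300$ apart in the supremum norm. By \eqref{eqn: many-slabs} and Lemma \ref{lem: product}, they are all bad with probability at most $\zeta^m$.

Suppose that $Q^1_{k,l}$ is full and not bad, and let $y\in\cR_r(\mathcal S\cap Q^1_{k,l})$ have $\ell_2(y)\ge n$. The $2$-tips $z$ of $y$ belong to $\mathcal S$. Those with $X_2(z-y)<n$ have $X_1(z)$ within $2w$ of $[k\sigma,(k+1)\sigma]$. Any subinterval of $[X_2(y),X_2(y)+n]$ of length $\sigma$ contains $X_2$-coordinates of such tips with at least
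\[
\tfrac12(\sigma-1-n/100)\ge n/50
\]
distinct integer parts. Hence $Q^2_{k,l+2}$ and $Q^2_{k,l+3}$ are full. In the same way, if $Q^2_{k,l}$ is full and not bad, then $Q^1_{k+2,l}$ and $Q^1_{k+3,l}$ are full.

\emph{Contours.} We finish with the usual argument for oriented percolation \cite{Durrett84}. To a site $x\in\Z^2$ associate $(k,l)=x_1(3,2)+x_2(2,3)$ and the three boxes $Q^1_{k,l}$, $Q^2_{k,l+2}$, $Q^2_{k,l+3}$. Call $x$ full if the first box is full, and bad if one of the three is bad. The origin is full. If $x$ is full and not bad, then $x+e_1$ and $x+e_2$ are full.

Let $\mathcal C$ be the set of sites reached from $0$ by oriented paths of full sites. It is finite, because $\mathcal S$ is. Its outer boundary is a dual circuit around $0$, of some length $L$. Half of the edges of this circuit lie immediately to the right of or above a site of $\mathcal C$. So at least $L/4$ sites, determined by the circuit, are bad. For an absolute $c>0$, we can select $cL$ of them whose boxes are far apart in the above sense. There are at most $L3^L$ circuits of length $L$. Hence, if $3\zeta<1$,
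\[
1\le\sum_{L\ge4}L\,3^L(3\zeta)^{cL}.
\]
This bounds $\zeta$ from below, and so $T$ from above, by absolute constants.
\end{proof}

\subsection{The comb}\label{sec: comb}
We now fix the constants. Let $G\ge\max\{2^{31},2^{14}C_1\}$ be an integer. Then take $\delta$ so small that
\begin{equation}\label{eqn: delta}
16\,G\,\delta\,\kappa\le1,\qquad\text{where }\kappa=2G+2C_1\big(37+\log(1/\delta)\big).
\end{equation}

\begin{Lemma}\label{lem: comb}
Let $(r,g)$ be admissible. Either $\Psi(n)\le W/\delta$ for all $n$, or there is an admissible gauge $(r^+,g^+)$ with $r^+\ge2r$ whose quantities $W^+,\nu^+$ satisfy
\[
\frac{W^+}{\nu^+}\le\frac12\,\frac W\nu,\qquad\text{and such that}\qquad\Psi(r^+/\delta)\le\frac W\delta .
\]
\end{Lemma}

\begin{proof}
\emph{Choice of the scale.} We have $\Psi(n_0)=\nu n_0\pi(n_0)$, so Lemma \ref{lem: criterion} gives
\begin{equation}\label{eqn: start}
\Psi(n_0)\le2C_1W<GW .
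\end{equation}
Suppose that the first alternative fails, and let $n>n_0$ be the least power of $2$ with $\Psi(n)\ge GW$. Since $\Psi(2m)\le2\Psi(m)$,
\begin{equation}\label{eqn: n}
GW\le\Psi(n)\le2GW .
\end{equation}
Put $r'=32n$ and $r^+=2^{37}n$. For powers of two $m\ge n_0$, Lemma \ref{lem: criterion} gives
\[
\Psi(2m)-\Psi(m)\le\nu m\pi(m)\le2C_1W\qquad\text{whenever }\delta\Psi(m)\le W .
\]
As $\delta\kappa\le1$, induction starting from \eqref{eqn: n} shows that
\begin{equation}\label{eqn: Psi-plus}
\Psi(r^+/\delta)\le\kappa W\le W/\delta .
\end{equation}

Define
\[
g^+(s)=\begin{cases}g(s),&s\le r,\\ 8G\nu\,(s\wedge r'),&s>r,\end{cases}\qquad N^+=8G\nu r' .
\]
For the gauge $(r^+,g^+)$ we have $\nu^+=2^{-29}G\nu\ge4\nu$. By \eqref{eqn: delta} and \eqref{eqn: Psi-plus},
\[
W^+\le W+16G\delta\,\Psi(r'/\delta)\le2W .
\]
It remains to prove that $(r^+,g^+)$ is admissible. By Lemma \ref{lem: amplify}, it suffices to show that $(r',g^+)$ is $2^{-30}$-admissible. Fix $i\ne j$, let $k$ be the third direction, and let $A$ be adapted and contained in an $i$-slab of width $r'$.

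\emph{One tooth.} For a vertex $y$, put $\bar\ell(y)=(\ell_k(y)\wedge n)\one_{\{\ell_k(y)\ge n_0\}}$, so that $\nu\,\E\bar\ell(y)=\Psi(n)$. Let
\[
\mathcal T(y)=\{z:\ z\text{ is a $k$-tip of }y,\ \ 2^{10}n_0\le X_k(z-y)\le8\bar\ell(y)\}.
\]
This set is adapted. Indeed, write $x=X_k(z-y)\ge2^{10}n_0$. The upper bound on $x$ says that $x\le8n$ and $\ell_k(y)\ge\lceil x/8\rceil$. By \eqref{eqn: local}, this is decided by height $x/2+4$, which is at most $h(z-y)$ by \eqref{eqn: height}.

The \emph{tooth} at $y$ is the set $I(y)=I_{kj}(\mathcal T(y))$ of Lemma \ref{lem: spread}. Note that $2^{10}n_0=8r/\epsilon$. If $\mathcal T(y)\ne\emptyset$, then $r\le\epsilon\bar\ell(y)$, and the points of $\mathcal T(y)$ have heights between $4r/\epsilon$ and $11\bar\ell(y)$ above $y$. Every vertex $x$ within distance $r$ of $\mathcal T(y)$ therefore satisfies
\begin{equation}\label{eqn: tooth}
x\in K_k^+(y),\qquad h(x-y)\le12\bar\ell(y),\qquad d_k(x,y)\le\delta\bar\ell(y).
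\end{equation}
By Lemma \ref{lem: spread}(2),
\begin{equation}\label{eqn: tooth-upper}
\#I(y)\le8\nu\bar\ell(y).
\end{equation}

The definition of the lifetime gives
\[
\sh{\mathcal T(y)}_k\ge\tfrac13\bar\ell(y)-2^9n_0\one_{\{\ell_k(y)\ge n_0\}} .
\]
By Lemma \ref{lem: spread}(3), \eqref{eqn: start} and \eqref{eqn: n}, it follows that
\[
\E\#I(y)\ge\tfrac18\big(\tfrac13\Psi(n)-2^9\Psi(n_0)\big)\ge\Psi(n)/32 .
\]
Call $y$ \emph{good} if $\#I(y)\ge\nu\bar\ell(y)/64>0$. The complementary event contributes at most $\Psi(n)/64$ to the last expectation. With \eqref{eqn: tooth-upper}, we obtain
\begin{equation}\label{eqn: good}
\nu\,\E[\bar\ell(y);\ y\text{ good}]\ge\Psi(n)/512 .
\end{equation}

\emph{Many teeth.} Let $I=I_{ik}(A)$. Define
\[
J(y)=\big[X_i(y)-\bar\ell(y)/G,\ X_i(y)+\bar\ell(y)/G\big]\quad\text{if $y$ is good},
\]
and $J(y)=\emptyset$ otherwise. This family is $k$-local by \eqref{eqn: local} and \eqref{eqn: tooth}. By \eqref{eqn: good} and \eqref{eqn: n}, we have $\E|J(y)|\ge a:=W/(256\nu)$.

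A good vertex has $\bar\ell(y)\ge r/\epsilon\ge256Gr$. An interval of length $2s\ge2r$ contains the $X_i$-coordinates of at most $4\nu s$ points of $I$. Therefore, for all $t$,
\[
\sum_{z\in I}p_z(t)\le4\Psi(n)/G\le b:=8W .
\]
Let $U=\bigcup_{y\in I}J(y)$. Lemma \ref{lem: launch}, with $w=r'$, and \eqref{eqn: Psi-plus} give
\begin{equation}\label{eqn: cover}
\E|U|\ge\frac{\E\sh A_i}{256\cdot32\cdot21}\ge2^{-18}\,\E\sh A_i .
\end{equation}
Also $|U|\le r'+2r+2n/G\le2r'$.

\emph{The capacity of the comb.} By the Vitali covering lemma, there is a set $Y\subset I$ of good vertices whose intervals are disjoint and have total length at least $|U|/3$. The set $Y$ need not be adapted, since we use it only to bound a capacity in each configuration. Let
\[
I'=\bigcup_{y\in Y}I(y).
\]
By \eqref{eqn: height} we have $\mathcal T(y)\subset\cR_{15n}(\{y\})$, and so $I'\subset\cR_{15n+2r}(A)\subset\cR_{r'}(A)$.

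By \eqref{eqn: tooth} and \eqref{eqn: delta}, the $X_i$-coordinates of $I(y)$ lie in the middle half of $J(y)$. Distinct teeth in $I'$ are therefore more than $r$ apart in this coordinate. In particular,
\begin{equation}\label{eqn: comb-size}
\#I'\ge\sum_{y\in Y}\frac{\nu\bar\ell(y)}{64}=\frac{G\nu}{128}\sum_{y\in Y}|J(y)|\ge\frac{G\nu}{384}|U| .
\end{equation}

We count the points of $I'$ in a $j$-column of width $s$. If $s\le r$, the column meets at most one tooth, and so contains at most $g(s)$ points. Suppose that $s>r$, and let $J$ be the range of $X_i$ defining the column. If the tooth at $y$ meets the column, then $J(y)$ meets $J$. There are two cases.
\begin{itemize}
\item At most two of these intervals are not contained in $J$. By Lemma \ref{lem: spread}(2), each of the corresponding teeth has at most $\nu s$ points in a $k$-slab of width $s$.
\item The other intervals have total length at most $s$. By \eqref{eqn: tooth-upper}, their teeth have at most $4G\nu s$ points altogether.
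\end{itemize}
The column thus contains at most $(4G+2)\nu s\le8G\nu s$ points of $I'$.

It follows that any $N^+$ or fewer points of $I'$ form a $j$-sparse set for $g^+$. The right side of \eqref{eqn: comb-size} is at most $N^+$, so it is a lower bound for the capacity of $\cR_{r'}(A)$ with respect to $g^+$. By \eqref{eqn: cover},
\[
\E\capa_j(\cR_{r'}(A))\ge\frac{G\nu}{384}\,2^{-18}\,\E\sh A_i\ge2^{-30}\,\frac{N^+}{r'}\,\E\sh A_i .
\]
Hence $(r',g^+)$ is $2^{-30}$-admissible.
\end{proof}

\subsection{Summation over scales}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Start from the admissible gauge $r_0=8$, $g_0\equiv1$, for which $W_0/\nu_0=8$. Apply Lemma \ref{lem: comb} repeatedly. We obtain admissible gauges $(r_m,g_m)$ with $W_m/\nu_m\le8\cdot2^{-m}$. If the first alternative occurs at step $m$, set $r_{m+1}=\infty$ and stop. Otherwise $r_m\to\infty$. At every step,
\[
\E\Big[\ell\wedge\frac{r_{m+1}}\delta\Big]-\E\Big[\ell\wedge\frac{r_m}\delta\Big]\le\E\Big[\ell\wedge\frac{r_{m+1}}\delta;\ \ell\ge\frac{r_m}\delta\Big]\le\frac{W_m}{\delta\nu_m}\le\frac8\delta\,2^{-m}.
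\]
Summing over $m$ gives $\E_p\ell\le24/\delta$ for all $p<p_c$. As noted at the start of this section, the same bound then holds at $p_c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB99} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999), 419--453.

\bibitem{AP96} P. Antal and A. Pisztora. On the chemical distance for supercritical Bernoulli percolation. \emph{Ann. Probab.} 24 (1996), 1036--1048.

\bibitem{BGN91} D. Barsky, G. Grimmett and C. Newman. Percolation in half-spaces: equality of critical densities and continuity of the percolation probability. \emph{Probab. Theory Related Fields} 90 (1991), 111--148.

\bibitem{BK85} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985), 556--569.

\bibitem{BG90} C. Bezuidenhout and G. Grimmett. The critical contact process dies out. \emph{Ann. Probab.} 18 (1990), 1462--1482.

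\bibitem{CHS23} S. Chatterjee, J. Hanson and P. Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Comm. Math. Phys.} 403 (2023), 83--153.

\bibitem{DHS21} M. Damron, J. Hanson and P. Sosoe. Strict inequality for the chemical distance exponent in two-dimensional critical percolation. \emph{Comm. Pure Appl. Math.} 74 (2021), 679--743.

\bibitem{DT19} M. Damron and P. Tang. Superlinearity of geodesic length in 2D critical first-passage percolation. In \emph{Sojourns in Probability Theory and Statistical Physics II}, Springer, 2019, 101--122.

\bibitem{DMMY26} I. {\DJ}ankovi\'c, M. Markering, J. Miller and Y. Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122.

\bibitem{DCH13} H. Duminil-Copin and A. Hammond. Self-avoiding walk is sub-ballistic. \emph{Comm. Math. Phys.} 324 (2013), 401--423.

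\bibitem{Durrett84} R. Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12 (1984), 999--1040.

\bibitem{GM04} O. Garet and R. Marchand. Asymptotic shape for the chemical distance and first-passage percolation on the infinite Bernoulli cluster. \emph{ESAIM Probab. Stat.} 8 (2004), 169--199.

\bibitem{GHL26} C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

\bibitem{Hammersley57} J. M. Hammersley. Percolation processes: lower bounds for the critical probability. \emph{Ann. Math. Statist.} 28 (1957), 790--795.

\bibitem{Kesten86} H. Kesten. Aspects of first passage percolation. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986, 125--264.

\bibitem{KZ93} H. Kesten and Y. Zhang. The tortuosity of occupied crossings of a box in critical percolation. \emph{J. Statist. Phys.} 70 (1993), 599--611.

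\bibitem{KN09} G. Kozma and A. Nachmias. The Alexander-Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009), 635--654.

\bibitem{Lyons92} R. Lyons. Random walks, capacity and percolation on trees. \emph{Ann. Probab.} 20 (1992), 2043--2088.

\bibitem{OAI26} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{SR20} P. Sosoe and L. Reeves. An estimate for the radial chemical distance in $2d$ critical percolation clusters. arXiv:2001.07872.

\bibitem{ZYDZ12} Z. Zhou, J. Yang, Y. Deng and R. M. Ziff. Shortest-path fractal dimension for percolation in two and three dimensions. \emph{Phys. Rev. E} 86 (2012), 061101.

\end{thebibliography}

\end{document}
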